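\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}

\usepackage{mathrsfs}
\usepackage{times}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newcommand\CC{\mathbb{C}}
\newcommand\NN{\mathbb{N}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cO{\mathscr{O}}
\newcommand\cE{\mathscr{E}}
\newcommand\cR{\mathscr{R}}
\newcommand\ee{\mathbf{e}}
\newcommand\fg{\mathfrak{g}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\gr{\operatorname{gr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Lie{\operatorname{Lie}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{definition}
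\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[The local inverse problem in several variables]
{The local inverse problem of differential Galois theory in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which linear algebraic groups are differential Galois groups
of integrable systems in $r$ variables near a normal crossing. For
$r=1$ the answer is a theorem of Ramis. For every $r$, we characterize
the groups that occur over the field of convergent Laurent series
attached to a generic weight vector. When $r\geq 2$ the problem is
arithmetic: to each polynomial $f$ with integer coefficients we attach
a solvable group, which is the Galois group of a germ of connection
with poles on $x_1\cdots x_r=0$ if and only if $f$ has a rational zero.
By the recent negative solution of Hilbert's tenth problem over $\QQ$,
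the local inverse problem is therefore undecidable in two or more
variables.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A linear ordinary differential equation whose coefficients are
convergent Laurent series has a differential Galois group, and the
\emph{local inverse problem} asks which complex linear algebraic groups
arise in this way. It was solved by Ramis~\cite{Ram}; see
also~\cite{MS} and Chapter~11 of~\cite{vdPS}. If $L(G)$ denotes the
normal subgroup generated by the tori of $G$, then $G$ occurs if and
only if $G/L(G)$ has a Zariski dense cyclic subgroup. The subject of
this article is the same problem for systems of partial differential
equations.

\begin{definition}
\label{def:local-group}
Let $\cO_x=\CC\{x_1,\dots,x_r\}[(x_1\cdots x_r)^{-1}]$. A
\textbf{connection} over $\cO_x$ is a finitely generated
$\cO_x$-module with an integrable connection. A linear algebraic group
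is a \textbf{local Galois group in $r$ variables} if it is isomorphic
to the differential Galois group of a connection over $\cO_x$.
\end{definition}

The theorems of Ramis are the differential counterpart of Abhyankar's
conjecture on covers of curves in characteristic $p$. In higher
dimension, Abhyankar proposed a description of the finite Galois
groups at a normal crossing~\cite{Abh}. Its differential translation
is that $G$ should occur exactly when $G/L(G)$ is commutative and
topologically generated by $r$ elements. Harbater and van der
Put~\cite{HP} found a further necessary condition in characteristic
$p$, which translates as follows:
\begin{equation}
\label{eqn:supplement}
\text{there is a homomorphism } \ZZ^r\to G
\text{ with Zariski dense image in } G/L(G).
\end{equation}
For $r=1$, this is the condition of Ramis. As far as we know, the
differential problem has remained open for every $r\geq 2$.

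A good deal is known about the structure of irregular connections in
several variables. Kedlaya~\cite{Ked} and Mochizuki~\cite{Moc1} proved
that they acquire a good formal decomposition after blowing up.
Connections with such a decomposition are classified by Stokes
structures, by work of Mochizuki~\cite{Moc1,Moc2} and
Sabbah~\cite{Sab1}. Teyssier~\cite{Tey} has shown that these structures
obey finiteness theorems with no analogue in one variable, so one
should expect the inverse problem to meet new obstructions.

We prove two results. The first concerns the field $K_w$ of convergent
Laurent series supported in cones on which a generic weight vector $w$
is positive. Series of this kind are the usual substitute for Laurent
series in several variables; see~\cite{McD} for algebraic equations and
Chapter~2 of~\cite{SST} for holonomic systems. We solve the inverse
problem over $K_w$ for all $r$: a group occurs if and only if it is
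generated by a \emph{tower}, a finite configuration of tori and of
homomorphisms from $\ZZ^r$ that is defined in group theoretic terms
(Theorem~\ref{thm:criterion}).

The second result is that, for $r\geq 2$, the problem contains
Hilbert's tenth problem over $\QQ$. Given a polynomial $f$ with integer
coefficients, we write down a solvable group $G_f$. It always
satisfies~\eqref{eqn:supplement}, and $G_f/L(G_f)$ is always
$\ZZ/2\times\CC^2$. Nevertheless, $G_f$ is a local Galois group in $r$
variables if and only if $f$ has a rational zero
(Theorem~\ref{thm:diophantine}). No hypothesis is made on the formal
structure of the connection. A recent preprint~\cite{OAI} proves that
the existence of rational zeros is undecidable. It follows that no
effective criterion can extend the theorem of Ramis to two or more
variables (Corollary~\ref{coro:undecidable}). This corollary is our
only use of~\cite{OAI}.

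Arithmetic enters for a geometric reason. In one variable, Stokes
matrices sit at points of a circle and can be chosen freely. In $r$
variables they sit on walls of a real $r$-dimensional torus, and each
one has to commute with the monodromy along its wall. The walls have
rational slopes, and the group can impose polynomial relations among
these slopes.

Here is the plan of the paper. In Section~\ref{sec:charts} we define
$K_w$ and use the theorem of Kedlaya to put a connection in a normal
form by a monomial change of coordinates
(Proposition~\ref{prop:scale}). Section~\ref{sec:stokes} describes the
connections in this form by linear algebra, and gives generators for
their Galois groups (Proposition~\ref{prop:data} and
Corollary~\ref{coro:density}). Towers are introduced in
Section~\ref{sec:towers}, where we prove Theorem~\ref{thm:criterion}.
Over the ring $\cO_x$, we show that generation by one tower is
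sufficient and that generation by $r$ towers with a common monodromy is
necessary (Theorem~\ref{thm:germs}). We do not obtain an exact
criterion over $\cO_x$, but these two conditions are equivalent for the
groups $G_f$, which we study in Section~\ref{sec:diophantine}.

\section{Monomial charts and scales}
\label{sec:charts}

Algebraic groups are linear and defined over $\CC$. The subgroup
\emph{generated} by a set is the smallest Zariski closed subgroup that
contains it. We write $\ee(t)=\exp(2\pi\sqrt{-1}\,t)$, and we denote
by $\Gamma=\ZZ^r$ the fundamental group of $(\CC^*)^r$. The exponent
$m\in\QQ^r$ of a monomial $x^m$ is regarded as a linear form on
$\Gamma$.

Let $M$ be a connection over $\cO_x$; it is automatically a projective
module. Let $V(M)$ be the space of its flat sections on the universal
cover of $\{0<|x_i|<\varepsilon\}$, for small $\varepsilon$. The
monodromy representation $\rho$ of $\Gamma$ on $V(M)$ is given by
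$(\rho(g)v)(\log x)=v(\log x-2\pi\sqrt{-1}\,g)$.

A \emph{tensor construction} on $M$ is a finite direct sum of tensor
products of copies of $M$ and its dual. The Galois group
$\Gal(M)\subseteq\GL(V(M))$ is the common stabilizer of the spaces
$V(M')$, where $M'$ runs over the subconnections of tensor
constructions. Conversely, every $\Gal(M)$-stable subspace of a tensor
construction on $V(M)$ is of this form. The same description holds over
a differential field; see Chapter~2 and Appendix~D of~\cite{vdPS}. We
also use the theorem of Chevalley, by which every closed subgroup of
$\GL(V)$ is the stabilizer of a line in a tensor construction on $V$.

\begin{definition}
\label{def:chart}
Let $\prec$ be a total order on the group $\ZZ^r$. A
\textbf{$\prec$-chart} is a system of monomials
$y=(x^{n_1},\dots,x^{n_r})$, where $n_1,\dots,n_r$ is a basis of
$\ZZ^r$ and all $n_k\succ 0$. A chart $y'$ is \textbf{finer} than $y$
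if each $y_k$ is a monomial in $y'$ with nonnegative exponents.
\end{definition}

If $y'$ is finer than $y$, then $\cO_y\subseteq\cO_{y'}$, and a
connection $M$ over $\cO_y$ gives a connection $M_{y'}$ over
$\cO_{y'}$. A change of chart is an automorphism of $(\CC^*)^r$.
Therefore $M$ and $M_{y'}$ have the same flat sections and the same
monodromy, and $\Gal(M_{y'})\subseteq\Gal(M)$.

\begin{lemma}
\label{lemma:charts}
Let $y$ be a $\prec$-chart.
\begin{enumerate}[1.]
\item Given finitely many $m\in\ZZ^r$ with $m\succ 0$, there is a finer
$\prec$-chart in which the monomials $x^m$ have nonnegative exponents.
\item Given $0\neq h\in\cO_y$, there is a finer $\prec$-chart $y'$ in
which $h$ is the product of its $\prec$-smallest monomial and a unit of
$\CC\{y'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add $n_1,\dots,n_r$ to the given vectors, and take a complete fan of
unimodular cones that refines the hyperplanes orthogonal to them. The
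convex hull of finitely many $\prec$-positive vectors does not contain
the origin. Hence there is $w'\in\RR^r$ that pairs positively with the
given vectors, and with the $\prec$-positive primitive normal vector of
each wall of the fan. The basis dual to the maximal cone that contains
$w'$ is the required chart.

For the second statement, the support of $h$ has finitely many elements
that are minimal for divisibility in $y$. Apply the first statement to
the differences between these and the $\prec$-smallest one.
\end{proof}

\begin{definition}
\label{def:Kw}
A \textbf{weight vector} is a vector $w\in\RR^r$ whose coordinates are
linearly independent over $\QQ$. It defines an order, for which
$m\succ0$ if $m\cdot w>0$. We denote by $K_w$ the union of the rings
$\cO_y$ over all charts for this order.
\end{definition}

By Lemma~\ref{lemma:charts}, the union is directed and $K_w$ is a
field. It carries the commuting derivations
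$x_i\,\partial/\partial x_i$, and its constants are $\CC$. For $r=1$
and $w>0$ it is the field of convergent Laurent series. An integrable
system over $K_w$ comes from a connection $M$ over some $\cO_y$. Any
differential submodule of a tensor construction is defined in a finer
chart. So the Galois group over $K_w$ is the intersection of the groups
$\Gal(M_{y'})$, over the charts $y'$ finer than $y$.

We denote by $\cE^{\varphi}$ the rank one connection with flat section
$e^{\varphi}$. For $m,m'\in\QQ^r$, the notation $m<m'$ means that
$m'-m$ is nonzero and has nonnegative coordinates.

\begin{definition}
\label{def:scale}
A \textbf{scale} is a sequence $\varphi=(\varphi_1,\dots,\varphi_s)$ of
the form $\varphi_i=x^{-m_i}h_i$, where $h_i\in\CC\{x\}$, $h_i(0)=1$,
and $0<m_1<\dots<m_s$ in $\QQ^r$. A connection $M$ over $\cO_x$
\textbf{admits the scale} $\varphi$ if, for some $N\geq 1$, it becomes
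isomorphic over
$\CC[[x_1^{1/N},\dots,x_r^{1/N}]][(x_1\cdots x_r)^{-1}]$ to a finite
sum
\begin{equation}
\label{eqn:formal}
\bigoplus_{c\in\CC^s}\cE^{c\cdot\varphi}\otimes\cR_c ,
\end{equation}
where the connections $\cR_c$ are regular.
\end{definition}

Each nonzero $c\cdot\varphi$ is a unit times one of the monomials
$x^{-m_i}$, so \eqref{eqn:formal} is a good decomposition in the sense
of~\cite{Ked,Moc2,Sab1}. The connections that admit a given scale are
closed under tensor constructions and subquotients.

The next statement is due to Kedlaya (Section~8 of~\cite{Ked}), and to
Mochizuki~\cite{Moc1} in the algebraic case; see also Chapter~11
of~\cite{Sab1}.

\begin{theorem}
\label{thm:kedlaya}
Let $M$ be a connection over $\cO_x$. There is a proper modification
$\pi:Y\to X$ of a neighborhood $X$ of the origin, with $Y$ smooth and
$W=\pi^{-1}(\{x_1\cdots x_r=0\})$ a normal crossing divisor, that has
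the following property. At each point of $W$, after ramification along
$W$ and formal completion, $\pi^*M$ is a finite sum of connections
$\cE^{\phi}\otimes\cR$, where $\cR$ is regular and $\phi$ is a ramified
meromorphic germ with poles on $W$. \qed
\end{theorem}

\begin{proposition}
\label{prop:scale}
Let $M$ be a connection over $\cO_x$, and let $\prec$ be an order for
which $x$ is a chart. Then $M_y$ admits a scale for some finer
$\prec$-chart $y$.
\end{proposition}

\begin{proof}
By the Chow lemma of Hironaka, the map $\pi$ in
Theorem~\ref{thm:kedlaya} is dominated near the origin by the blow-up
of a nonzero ideal of $\CC\{x\}$. By Lemma~\ref{lemma:charts}, this
ideal becomes principal in a finer chart $y$. The map $y\mapsto x$ then
lifts to a germ of holomorphic map to $Y$. A local equation of a branch
of $W$ pulls back to a divisor of a monomial, that is, to a monomial
times a unit. Hence the ramified formal decomposition of $\pi^*M$ pulls
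back to one of $M_y$, with exponents $\phi$ in
$\CC\{y^{1/N}\}[(y_1\cdots y_r)^{-1}]$ for some $N$.

These exponents and their conjugates under $\Gamma$ span a finite
dimensional vector space, on which $\Gamma$ acts through a finite
quotient. Each eigenspace lies in $y^m\cO_y$ for some $m\in\QQ^r$. By
Gaussian elimination, there is a basis of eigenvectors whose
$\prec$-smallest monomials are pairwise distinct and have coefficient
one. Use Lemma~\ref{lemma:charts} to refine the chart so that each
basis element is a monomial times a unit, and so that the exponents of
these monomials, together with $0$, are totally ordered by $<$. The
basis elements without a pole can be discarded, because their
exponentials are units. The remaining ones form a scale.
\end{proof}

\section{Stokes data for connections that admit a scale}
\label{sec:stokes}

In this section we reduce the connections that admit a fixed scale
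$\varphi$ to linear algebra. We use the induction on levels
of~\cite{Moc2,Sab1}, together with the classical description of a
single level by Stokes matrices.

\begin{notation}
\label{not:levels}
Write $m_i=\kappa_i\mu_i$, where $\kappa_i\in\QQ_{>0}$ and
$\mu_i:\Gamma\to\ZZ$ is surjective. The group $\Gamma$ acts on $\CC^s$
by $(gc)_i=\ee(m_i\cdot g)\,c_i$. For $\theta\in\RR^r$ and distinct
$c,c'\in\CC^s$, we write $c'<_\theta c$ if
\[
\operatorname{Re}\big((c_i'-c_i)\,\ee(-m_i\cdot\theta)\big)<0
\]
for the largest index $i$ such that $c_i'\neq c_i$.
\end{notation}

The relation $c'<_\theta c$ says that $e^{(c'-c)\cdot\varphi}$ decays
near the direction $\arg x=2\pi\theta$.

\begin{definition}
\label{def:stokes-structure}
A family of subspaces $V_{\theta,c}$ of a finite dimensional vector
space $V$, indexed by $\theta\in\RR^r$ and $c\in\CC^s$, is
\textbf{split} on a set $\Omega\subseteq\RR^r$ by a grading
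$V=\bigoplus V_c$ if
$V_{\theta,c}=\bigoplus_{c'\leq_\theta c}V_{c'}$ for all $c$ and all
$\theta\in\Omega$. A \textbf{Stokes structure} is a locally split
family, together with a representation $\rho:\Gamma\to\GL(V)$ such that
$\rho(g)V_{\theta,c}=V_{\theta+g,\,gc}$.
\end{definition}

Morphisms are the $\Gamma$-equivariant linear maps that respect the
families. The Riemann--Hilbert correspondence for good connections, at
a point where $r$ branches meet, reads as follows; see~\cite{Moc2},
Chapters~9 and~12 of~\cite{Sab1}, and Section~2.d of~\cite{Sab2}.

\begin{theorem}
\label{thm:RH}
If $M$ admits the scale $\varphi$, let $V_{\theta,c}$ be the space of
those $v\in V(M)$ for which $e^{-c\cdot\varphi}v$ has moderate growth
on a small polysector around $\arg x=2\pi\theta$. The
decomposition~\eqref{eqn:formal} lifts to small polysectors, and its
lifts split this family. The resulting functor, from connections that
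admit the scale $\varphi$ to Stokes structures, is an equivalence of
categories. \qed
\end{theorem}

Lifts of~\eqref{eqn:formal} can be tensored and dualized, so the
equivalence respects tensor constructions. They can also be restricted
to a finer chart, which has the following consequence.

\begin{corollary}
\label{coro:finer}
If $M$ admits a scale and $y$ is a finer chart, then
$\Gal(M_y)=\Gal(M)$.
\end{corollary}

\begin{proof}
A scale for $M$ is also a scale for $M_y$, and the two connections have
the same Stokes structure. By Theorem~\ref{thm:RH}, the same subspaces
of tensor constructions come from subconnections in both charts.
\end{proof}

We next recall the case of one level on the real line. Fix $\kappa>0$.
For $t\in\RR$ and $a,a'\in\CC$, write $a'<_t a$ if
$\operatorname{Re}((a'-a)\ee(-\kappa t))<0$. If $V_{t,a}$ is a locally
split family, the quotients $V_{t,a}/\sum_{a'<_ta}V_{t,a'}$ form a
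local system on $\RR$. We identify it with a vector space $\gr_aV$, and
we put $\gr V=\bigoplus_a\gr_aV$. A splitting is then an isomorphism
$\gr V\to V$. We call $t$ \emph{singular} if $(a'-a)\ee(-\kappa t)$ is
real for two distinct degrees $a,a'$ that occur in $\gr V$.

If $t$ is not singular, there is a unique splitting $P_t$ on the
interval $[t-\frac1{4\kappa},t+\frac1{4\kappa}]$; see Section~5
of~\cite{Mal}, and also~\cite{Boa}. By uniqueness, $P_t$ is locally
constant in $t$ and is compatible with tensor constructions. It is also
compatible with any morphism $h:V\to V'$, as one sees from the
automorphism $1+h$ of $V\oplus V'$.

\begin{lemma}
\label{lemma:one-level}
For $\tau\in\RR$, let $u_\tau=P_{\tau-}^{-1}P_{\tau+}\in\GL(\gr V)$.
Then $u_\tau$ is unipotent, and the homogeneous components of
$\log u_\tau$ have their degrees on the ray $-\ee(\kappa\tau)\RR_{>0}$.
The functor $V\mapsto(\gr V,(u_\tau))$ is an equivalence between
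locally split families and $\CC$-graded vector spaces endowed with
operators $u_\tau$ of this kind.
\end{lemma}

\begin{proof}
Both $P_{\tau-}$ and $P_{\tau+}$ split the family for
$|t-\tau|<\frac1{4\kappa}$. So a nonzero component of $u_\tau-1$ has a
degree $a$ with $a<_t0$ for all these $t$, which means that $a$ lies on
the stated ray. The same then holds for $\log u_\tau$.

Conversely, let a graded space $V=\bigoplus V_a$ and operators $u_\tau$
be given. Define $P_t$ by $P_{0+}=1$ and $P_{\tau+}=P_{\tau-}u_\tau$,
and put $V_{t,a}=P_{t+}\big(\bigoplus_{a'\leq_ta}V_{a'}\big)$. The
operator $u_\tau$ preserves $\bigoplus_{a'\leq_ta}V_{a'}$ whenever
$|t-\tau|<\frac1{4\kappa}$. Hence, for $t$ not singular, $P_t$ splits
the family on $[t-\frac1{4\kappa},t+\frac1{4\kappa}]$. The two
constructions are inverse to each other.
\end{proof}

\begin{definition}
\label{def:data}
A \textbf{Stokes datum} on $V$ consists of a grading
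$V=\bigoplus_{c\in\CC^s}V_c$, representations $\rho_0,\dots,\rho_s$ of
$\Gamma$, and unipotent operators $u_{i,\tau}$, for $1\leq i\leq s$ and
$0<\tau\leq1$, that satisfy the following conditions.
\begin{enumerate}[\quad 1.]
\item $\rho_0(g)V_c=V_{gc}$ for all $g\in\Gamma$.
\item The operator $\log u_{i,\tau}$ commutes with
$\rho_{i-1}(\ker\mu_i)$. It maps $V_c$ into the sum of the $V_{c'}$
such that $c'_i-c_i\in-\ee(\kappa_i\tau)\RR_{>0}$ and $c'_j=c_j$ for
$j>i$.
\item We have $\rho_i=\rho_{i-1}$ on $\ker\mu_i$. If $\mu_i(\gamma)=1$,
then $\rho_i(\gamma)=\big(\prod_\tau u_{i,\tau}\big)\rho_{i-1}(\gamma)$,
where $\tau$ increases from left to right.
\end{enumerate}
\end{definition}

By the second condition, only finitely many $u_{i,\tau}$ differ from
the identity. Morphisms of Stokes data are the graded linear maps that
commute with $\rho_0$ and with the $u_{i,\tau}$.

\begin{proposition}
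\label{prop:data}
Stokes structures are equivalent to Stokes data. The equivalence
preserves the underlying vector space and tensor constructions, and it
identifies $\rho$ with $\rho_s$.
\end{proposition}

\begin{proof}
For $0\leq k\leq s$, define a \emph{$k$-structure} on $V$ to consist of
a representation $\rho_k$ of $\Gamma$, a grading by the coordinates
$(c_{k+1},\dots,c_s)$, and a locally split family on each graded piece,
indexed by $\theta\in\RR^r$ and $(c_1,\dots,c_k)$. The grading and the
families are required to be equivariant under $\rho_k$. An
$s$-structure is a Stokes structure, and a $0$-structure is a grading
with a representation as in the first condition of
Definition~\ref{def:data}. It suffices to show that a $k$-structure
amounts to a $(k-1)$-structure together with operators $u_{k,\tau}$ as
in the other two conditions.

Given a $k$-structure, write its indices as $(c',a)$, with
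$c'\in\CC^{k-1}$ and $a\in\CC$. On each graded piece, consider the
coarse family $V_{\theta,a}=\sum_{c'}V_{\theta,(c',a)}$. A local
splitting shows that it is locally split for the order $<_t$, where
$t=\mu_k(\theta)$ and $\kappa=\kappa_k$. In particular it is locally
constant on the fibers of $\mu_k:\RR^r\to\RR$. These fibers are
connected, so the coarse family depends only on $t$.

The images of the $V_{\theta,(c',a)}$ in $\gr_aV$ form a locally split
family. Together with the representation $\rho_{k-1}$ induced by
$\rho_k$, they give a $(k-1)$-structure on $\gr V$. By the definition
of $<_\theta$, the space $V_{\theta,(c',a)}$ is the preimage in
$V_{\theta,a}$ of its image in $\gr_aV$. Conversely, the preimages of
arbitrary locally split families on the spaces $\gr_aV$ form a locally
split family, since a grading of $\gr V$ can be lifted by a local
splitting of the coarse family. Thus a $k$-structure is the same as an
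equivariant coarse family together with a $(k-1)$-structure on $\gr V$
whose representation is the induced one.

Now apply Lemma~\ref{lemma:one-level} to the coarse family on each
graded piece. An equivariant coarse family corresponds to operators
$u_\tau$, for $\tau\in\RR$, such that
\[
\rho_{k-1}(g)\,u_\tau\,\rho_{k-1}(g)^{-1}=u_{\tau+\mu_k(g)},
\]
and the two representations are related by
$\rho_k(g)P_t=P_{t+\mu_k(g)}\rho_{k-1}(g)$. Such operators are
determined by those with $0<\tau\leq1$, and the only relation among the
latter is that they commute with $\rho_{k-1}(\ker\mu_k)$. We call them
$u_{k,\tau}$. Finally, identify $\gr V$ with $V$ by means of $P_{0+}$.
Then $P_{1+}=\prod_\tau u_{k,\tau}$, which gives the third condition.
\end{proof}

Given a Stokes datum, let $T_i\subseteq\GL(V)$ be the group of
operators that act on each $V_c$ by $\lambda(c_i)$, for some
homomorphism of abstract groups $\lambda:\CC\to\CC^*$. This is an
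algebraic torus. Its character group is the subgroup of $\CC$ generated
by the $c_i$ that occur in the grading. For $r=1$, the next statement
is the density theorem of Ramis (Chapter~8 of~\cite{vdPS}).

\begin{corollary}
\label{coro:density}
If $M$ admits a scale, then $\Gal(M)$ is generated by $\rho_0(\Gamma)$,
the tori $T_i$, and the operators $u_{i,\tau}$ of its Stokes datum.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:RH} and Proposition~\ref{prop:data}, a subspace of
a tensor construction on $V(M)$ comes from a subconnection if and only
if it is graded and stable under $\rho_0(\Gamma)$ and the $u_{i,\tau}$.
It is graded if and only if it is stable under the $T_i$. Now apply the
theorem of Chevalley.
\end{proof}

\section{Towers and differential Galois groups}
\label{sec:towers}

We now keep only the part of a Stokes datum that can be seen inside the
Galois group. The linear forms $\mu_i$ remain, while the numbers
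$\kappa_i$ and the directions $\tau$ are forgotten.

\begin{definition}
\label{def:tower}
Let $G$ be an algebraic group with Lie algebra $\fg$. Consider tori
$T_1,\dots,T_s\subseteq G$, surjective homomorphisms
$\mu_1,\dots,\mu_s:\Gamma\to\ZZ$, and homomorphisms
$\rho_0,\dots,\rho_s:\Gamma\to G$. A \textbf{Stokes vector of level
$i$} is an element of $\fg$ on which $T_i$ acts by a nontrivial
character, and which is fixed by $T_{i+1},\dots,T_s$ and by
$\rho_{i-1}(\ker\mu_i)$. Let $S_i$ be the subgroup generated by the
exponentials of these vectors. The data form a \textbf{tower of rank
$r$} in $G$ if the following conditions hold for all $i$.
\begin{enumerate}[\quad 1.]
\item The torus $T_i$ commutes with the other $T_j$, is normalized by
$\rho_0(\Gamma)$, and is centralized by $\rho_0(\ker\mu_i)$.
\item We have $\rho_i=\rho_{i-1}$ on $\ker\mu_i$, and
$\rho_i(g)\in S_i\,\rho_{i-1}(g)$ for all $g\in\Gamma$.
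\end{enumerate}
The \textbf{monodromy} of the tower is $\rho_s$. The subgroup
\textbf{generated} by the tower is the one generated by
$\rho_0(\Gamma)$, the $T_i$ and the $S_i$.
\end{definition}

\begin{remark}
\label{remark:tower}
A Stokes vector $\eta$ shifts the weights of $T_i$ in any
representation, so it is nilpotent. Hence $S_i$ is connected, and each
of its elements is a finite product of exponentials $\exp\eta$.

The groups $S_1,\dots,S_{i-1}$ centralize $T_i$. Therefore
$\rho_0,\dots,\rho_{i-1}$ all act on $T_i$ in the same way. It follows
that $\rho_{i-1}(\ker\mu_i)$ centralizes $T_i$, and that
$\rho_{i-1}(\Gamma)$ normalizes $S_i$. In particular, if
$\mu_i(\gamma)=1$, every element of $S_i\,\rho_{i-1}(\gamma)$ is the
value at $\gamma$ of a unique $\rho_i$ as in the second condition.
\end{remark}

\begin{lemma}
\label{lemma:to-tower}
Suppose that $M$ admits a scale, and let $G\subseteq\GL(V(M))$ be a
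closed subgroup that contains $\Gal(M)$. Then there is a tower in $G$
whose monodromy is that of $M$, and which generates a subgroup
containing $\Gal(M)$.
\end{lemma}

\begin{proof}
Take $T_i$, $\mu_i$ and $\rho_i$ from the Stokes datum of $M$. The first
condition of Definition~\ref{def:tower} follows from
$\rho_0(g)V_c=V_{gc}$. By Corollary~\ref{coro:density},
$\log u_{i,\tau}$ lies in $\fg$, and so do its components under $T_i$.
These have nontrivial characters. They are fixed by
$T_{i+1},\dots,T_s$ and $\rho_{i-1}(\ker\mu_i)$, because those groups
commute with $T_i$ and fix $\log u_{i,\tau}$. Thus $u_{i,\tau}\in S_i$.
This gives the second condition, and the last assertion follows from
Corollary~\ref{coro:density}.
\end{proof}

\subsection{The inverse problem over $K_w$}
\label{subsec:Kw}

In a tower, an element $\gamma$ with $\mu_i(\gamma)=1$ acts on $T_i$
through $\rho_0$. This automorphism has finite order, since the
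centralizer of a torus has finite index in its normalizer. We call the
tower \emph{cyclotomic} if, for each $i$, the eigenvalues of this
automorphism on the character group $X^*(T_i)$ are roots of unity of
one and the same order $d_i$.

\begin{lemma}
\label{lemma:cyclotomic}
The subgroup generated by a tower is also generated by a cyclotomic
tower.
\end{lemma}

\begin{proof}
Fix $i$, and let $\Lambda=\ker\mu_i$ and $\mu_i(\gamma)=1$. The
isotypic decomposition of the rational cocharacters of $T_i$ under
$\gamma$ writes $T_i$ as a product of $\gamma$-stable subtori
$T^{(1)},\dots,T^{(q)}$, each with eigenvalues of a single order.
Replace level $i$ by $q$ levels with these tori, all with the form
$\mu_i$. The new intermediate homomorphisms will agree with
$\rho_{i-1}$ on $\Lambda$, and this already determines the
corresponding groups $S^{(1)},\dots,S^{(q)}$.

Let $\mathfrak c\subseteq\fg$ be the subspace fixed by
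$T_{i+1},\dots,T_s$ and $\rho_{i-1}(\Lambda)$. The Lie algebra of
$S^{(k)}$ is generated by those weight spaces of $T_i$ in $\mathfrak c$
whose character is nontrivial on $T^{(k)}$ and trivial on $T^{(l)}$ for
$l>k$. Hence the $S^{(k)}$ generate $S_i$. For $l<k$, the group
$S^{(l)}$ centralizes all the groups that enter the definition of
$S^{(k)}$, so it normalizes $S^{(k)}$. Therefore
$S_i=S^{(q)}\cdots S^{(1)}$. Write
$\rho_i(\gamma)=s_q\cdots s_1\,\rho_{i-1}(\gamma)$ with
$s_k\in S^{(k)}$, and let the $k$-th intermediate homomorphism send
$\gamma$ to $s_k\cdots s_1\,\rho_{i-1}(\gamma)$. The other levels are
not affected.
\end{proof}

The following is our extension of the theorem of Ramis.

\begin{theorem}
\label{thm:criterion}
Let $w\in\RR^r$ be a weight vector. An algebraic group $G$ is the
differential Galois group of an integrable system over $K_w$ if and
only if it is generated by a tower of rank $r$. In this case, $G$ is
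also a local Galois group in $r$ variables.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:scale}, a system over $K_w$ comes from a
connection $M$ that admits a scale in some chart. By
Corollary~\ref{coro:finer}, its Galois group is $\Gal(M)$. This group
is generated by a tower by Lemma~\ref{lemma:to-tower}.

For the converse, take a cyclotomic tower that generates $G$, and a
faithful representation $V$ of $G$. We construct a Stokes datum on $V$.
The signs of the $\mu_i$ play no role in Definition~\ref{def:tower}, so
we may assume that $\mu_i\cdot w>0$. Choose $\gamma_i$ with
$\mu_i(\gamma_i)=1$. For each $i$, choose Stokes vectors
$\eta_{i,1},\dots,\eta_{i,N_i}$ of level $i$ such that
\[
\rho_i(\gamma_i)=\exp(\eta_{i,1})\cdots\exp(\eta_{i,N_i})\,
\rho_{i-1}(\gamma_i).
\]
By inserting pairs $\eta,-\eta$, we may assume that these vectors span
the same space as all the Stokes vectors of level $i$.

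Choose $N\in\NN$ such that $(N\mu_{i+1}-\mu_i)\cdot w>0$ for all $i<s$.
By Lemma~\ref{lemma:charts}, there is a chart $y$ in which the $\mu_i$
and the $N\mu_{i+1}-\mu_i$ have nonnegative coordinates. Choose
$\kappa_i\in\frac1{d_i}+\NN$ with $\kappa_i\geq N_i$ and
$\kappa_{i+1}>N\kappa_i$. Then the monomials $x^{-\kappa_i\mu_i}$ form
a scale in the chart $y$.

Since the tower is cyclotomic, $X^*(T_i)\otimes\QQ$ is a vector space
over the $d_i$-th cyclotomic field. So there is an injective
homomorphism $\iota_i:X^*(T_i)\to\CC$ that turns the action of
$\rho_0(\gamma_i)$ on weights into multiplication by
$\ee(1/d_i)=\ee(\kappa_i)$. Grade $V$ by giving the degree
$(\iota_1(\alpha_1),\dots,\iota_s(\alpha_s))$ to the subspace on which
each $T_i$ acts by $\alpha_i$. Then $\rho_0(g)V_c=V_{gc}$. As the
$\iota_i$ are injective, the tori attached to this grading are the
given $T_i$.

Let $\alpha$ be the character of $T_i$ on $\eta_{i,k}$. The interval
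$(\frac{k-1}{\kappa_i},\frac{k}{\kappa_i}]$ lies in $(0,1]$, and it
contains exactly one $\tau$ such that
$\iota_i(\alpha)\in-\ee(\kappa_i\tau)\RR_{>0}$. Put
$u_{i,\tau}=\exp(\eta_{i,k})$ for this $\tau$, and let the remaining
$u_{i,\tau}$ be the identity. All the conditions of
Definition~\ref{def:data} hold.

By Theorem~\ref{thm:RH} and Proposition~\ref{prop:data}, this datum
comes from a connection $M$ over $\cO_y$. A closed subgroup that
contains $\exp(\eta_{i,k})$ contains $\exp(\CC\eta_{i,k})$. Hence the
$u_{i,\tau}$ generate $S_i$, and Corollary~\ref{coro:density} gives
$\Gal(M)=G$. So $G$ is a local Galois group, and by
Corollary~\ref{coro:finer} it is also the Galois group of $M$ over
$K_w$.
\end{proof}

In particular, the class of Galois groups over $K_w$ does not depend on
$w$. Condition~\eqref{eqn:supplement} does not describe this class,
even among reductive groups.

\begin{example}
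\label{ex:quaternion}
Let $Q_8\subset\SL_2$ be the quaternion group, and let $G$ be the
quotient of $\SL_2\times Q_8$ by the diagonal subgroup $\{\pm1\}$. Then
$G/L(G)=(\ZZ/2)^2$. The diagonal copy of $Q_8$ has commutative image in
$G$, so~\eqref{eqn:supplement} holds for $r\geq2$.

Suppose that a tower generates $G$. Each $\rho_l$ maps $\Gamma$ onto
$(\ZZ/2)^2$. Since this group is not cyclic, $\rho_{i-1}(\ker\mu_i)$
contains the class of a pair $(h,q)$ with $q\neq\pm1$. Some element
$(h',q')$ of $\rho_{i-1}(\Gamma)$ satisfies $qq'=-q'q$. The two classes
commute, so $hh'=-h'h$, and $h$ has trace zero. Such an $h$ fixes no
nonzero nilpotent element of $\mathfrak{sl}_2$. Hence all the $S_i$ are
trivial, and the tower generates a solvable group, a contradiction.
Thus $G$ is not a Galois group over $K_w$ for any $r$.
\end{example}

\subsection{Arbitrary connections over $\cO_x$}
\label{subsec:germs}

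The Galois group of a connection that does not admit a scale can shrink
in a finer chart. For instance, $\cE^{x_2/x_1}$ becomes trivial in the
chart $(x_1,x_2/x_1)$. It can be recovered by using one chart for each
branch of the polar divisor.

\begin{theorem}
\label{thm:germs}
Every local Galois group in $r$ variables is generated by $r$ towers of
rank $r$ that have the same monodromy.
\end{theorem}

\begin{proof}
Let $G=\Gal(M)$. For $1\leq k\leq r$, let $\prec_k$ be a lexicographic
order on $\ZZ^r$ that compares the $k$-th coordinates first. By
Proposition~\ref{prop:scale}, there is a $\prec_k$-chart $y^{(k)}$,
finer than $x$, in which $M$ admits a scale. In view of
Lemma~\ref{lemma:to-tower}, it is enough to show that the subgroup
$G'\subseteq G$ generated by the groups $\Gal(M_{y^{(k)}})$ is all of
$G$.

The cone dual to the exponents of $y^{(k)}$ lies in the positive
orthant and contains the $k$-th coordinate vector. So this vector spans
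one of its edges. In other words, one coordinate of $y^{(k)}$ has
degree one in $x_k$ and the others do not involve $x_k$. Hence every
neighborhood of the origin of the chart contains points at which
$y^{(k)}\mapsto x$ is a local isomorphism onto a neighborhood of a
point where $x_k$ is the only vanishing coordinate.

By the theorem of Chevalley, $G'$ is the stabilizer of a line
$\CC v\subseteq V(M')$, for some tensor construction $M'$. Write $M'$
as a direct summand of $\cO_x^N$, and let $v_1\neq0,v_2,\dots,v_N$ be
the coordinates of $v$. The line is stable under monodromy, so the
quotients $v_i/v_1$ are single valued meromorphic functions on a small
polydisc minus the divisor $x_1\cdots x_r=0$. In each chart $y^{(k)}$
the line comes from a subconnection, so these quotients are meromorphic
at the origin of that chart. They therefore extend meromorphically
across some smooth point of each branch of the divisor. By the
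extension theorems of Thullen and Levi for meromorphic
functions~\cite{Siu}, they extend to the whole polydisc.

Clearing denominators, we obtain a nonzero element of $M'$ that is
proportional to $v$. The elements of $M'$ with this property form a
subconnection of rank one, whose space of flat sections is $\CC v$.
Thus $G$ stabilizes $\CC v$, and $G=G'$.
\end{proof}

The tori of a tower act trivially on $G/L(G)$, so the $T_i$ and the
$S_i$ lie in $L(G)$. Theorem~\ref{thm:germs} therefore implies
that~\eqref{eqn:supplement} is a necessary condition.

\section{The undecidability of the inverse problem via rational points}
\label{sec:diophantine}

In this section $r\geq2$. We construct the groups $G_f$ and decide when
they are generated by towers. The idea of encoding polynomial equations
by linear incidences, and thereby reaching Hilbert's tenth problem over
$\QQ$, is familiar from the realization problem for
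matroids~\cite{Stu}.

\begin{notation}
\label{not:maps}
Let $f$ be a polynomial with integer coefficients in $m$ variables. Put
$n=2m+2$ and $t_0=1$, and consider
\[
F=\{\,t_1-2,\ t_2-3,\ f(t_3-t_4,\dots,t_{n-1}-t_n)\,\}
\subset\ZZ[t_1,\dots,t_n].
\]
Let $\delta\geq1$ bound the degrees in $F$, and let $\CC[t]_{\leq\delta}$
be the space of polynomials of degree at most $\delta$. Let $E_1$ be
the space of linear functionals on $\CC[t]_{\leq\delta}$ that vanish on
$F$, let $E_2$ be the dual of $\CC[t]_{\leq\delta-1}$, and let
$Z=\CC\oplus\CC\oplus E_2$. For $0\leq j\leq n$, define linear maps
$b:\CC^2\to Z$ and $p_{jk}:E_k\to Z$ by
\begin{align*}
b(\xi)&=(\xi_1,\ \xi_2,\ 0),\\
p_{j1}(\lambda)&=(\lambda(1),\ 0,\ q\mapsto\lambda(t_jq)),\\
p_{j2}(\lambda)&=(0,\ \lambda(1),\ -\lambda).
\end{align*}
\end{notation}

If $F$ has a rational zero, then so does $f$. If $f$ has a rational
zero, then $F$ has one whose coordinates are all nonzero.

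For $k=1,2$, let $B_k=E_k\rtimes\CC^*$ be the group of translations and
homotheties of $E_k$, with the law
$(\lambda,h)(\lambda',h')=(\lambda+h\lambda',hh')$. Let $A=\CC^2$ and
$B=A\times B_1\times B_2$. For $0\leq j\leq n$, define a representation
$W_j=\CC v\oplus\CC u_1\oplus\CC u_2\oplus Z$ of $B$ as follows. The
element $(\xi,(\lambda_1,h_1),(\lambda_2,h_2))$ acts trivially on $Z$,
and
\begin{equation}
\label{eqn:action}
v\longmapsto v-b(\xi),\qquad
u_k\longmapsto h_k^{-1}\big(u_k+p_{jk}(\lambda_k)\big).
\end{equation}
Let $D_0,\dots,D_n$ be the diagonal tori of the factors of
$\SL_2^{n+1}$, and let $\sigma\in\SL_2^{n+1}$ have all its components
equal to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
These generate a group $N$ with two connected components.

\begin{definition}
\label{def:Gf}
Let $H=N\times B$ and $U=\bigoplus_{j=0}^nU_j$, where
$U_j=\CC^2\otimes W_j$ and $N$ acts on $\CC^2$ through its $j$-th
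component. The \textbf{group associated to $f$} is $G_f=U\rtimes H$.
\end{definition}

The group $G_f$ is solvable, and it has the Levi subgroup
$R=N\times\CC^*\times\CC^*$. Denote by $\psi_j$ the character of
$H^\circ$ given by the first diagonal entry in $D_j$, and by $\chi_k$
the character $h_k$. The weights of the torus $R^\circ$ on $U_j$ are
\begin{equation}
\label{eqn:weights}
\psi_j^{\pm1},\qquad \psi_j^{\pm1}\chi_1^{-1},\qquad
\psi_j^{\pm1}\chi_2^{-1}.
\end{equation}
Conjugation by an element of $H$ outside $H^\circ$ inverts $\psi_j$ and
fixes $\chi_k$. Since the weights on $U$, $E_1$ and $E_2$ are
nontrivial, $G_f/L(G_f)=\ZZ/2\times A$. The commutative subgroup
$\langle\sigma\rangle\times A$ shows that~\eqref{eqn:supplement} holds
for every $f$.

\subsection{From a rational zero to a tower}

The coordinates of the zero become the slopes of the linear forms in
the tower.

\begin{proposition}
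\label{prop:sufficient}
If $f$ has a rational zero, then $G_f$ is generated by a tower of rank
$r$.
\end{proposition}

\begin{proof}
Let $a=(a_1,\dots,a_n)$ be a rational zero of $F$ with nonzero
coordinates, and put $a_0=1$. Let $\lambda_1\in E_1$ and
$\lambda_2\in E_2$ be evaluation at $a$. Then
\begin{equation}
\label{eqn:identity}
b(1,a_j)=p_{j1}(\lambda_1)+a_j\,p_{j2}(\lambda_2),
\qquad 0\leq j\leq n.
\end{equation}
Choose a positive integer $e$ such that $ea_j\in4\ZZ$ for all $j$. For
$g=(g_1,\dots,g_r)\in\Gamma$, put
\[
\rho_0(g)=\big(\sigma^{g_2},\,(eg_1,g_2)\big)\in N\times A .
\]

The tower has $n+3$ levels. For $k=1,2$, let $T_k$ be the subgroup
$\CC^*$ of $B_k$, let $\mu_k(g)=g_1$, and let $\rho_k(g)$ be the
product of $\rho_{k-1}(g)$ and the translation $g_1\lambda_k\in B_k$.
For $0\leq j\leq n$, let
\[
T_{j+3}=D_j,\qquad \mu_{j+3}(g)=g_2-ea_jg_1,\qquad \rho_{j+3}=\rho_2 .
\]
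The tori commute and are normalized by $\rho_0(\Gamma)$, which
centralizes $T_1$ and $T_2$. On $\ker\mu_{j+3}$ we have
$g_2\in4\ZZ$, so $\sigma^{g_2}=1$. This gives the first condition of
Definition~\ref{def:tower}. Every element of $E_k$ is a Stokes vector
of level $k$, and the second condition follows.

For $g\in\ker\mu_{j+3}$, the component of $\rho_2(g)$ in $A$ is
$eg_1(1,a_j)$. By~\eqref{eqn:action} and~\eqref{eqn:identity},
$\rho_2(g)$ fixes $z_j=v+e\,u_1+ea_j\,u_2\in W_j$. So the two weight
vectors of $D_j$ in $\CC^2\otimes z_j$ are Stokes vectors of level
$j+3$.

The subgroup $G'$ generated by the tower contains $B_1$, $B_2$ and the
$D_j$. It contains $A$, in which $\rho_0(4\Gamma)$ is Zariski dense,
and then it contains $\sigma$. Thus $H\subseteq G'$, and $G'\cap U$ is
an $H$-submodule that contains $\CC^2\otimes z_j$. As $a_j\neq0$, the
action of $T_1\times T_2$ shows that it contains $\CC^2\otimes v$,
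$\CC^2\otimes u_1$ and $\CC^2\otimes u_2$. The images of $b$ and
$p_{j2}$ span $Z$, so it contains $U_j$. Hence $G'=G_f$.
\end{proof}

\subsection{From towers to a rational zero}

Throughout this subsection, we assume that $G_f$ is generated by a
family of towers with a common monodromy $\rho$. The groups $T_i$ and
$S_i$ of these towers lie in $L(G_f)$. So all the homomorphisms
$\rho_l$ of all the towers induce the same map
$\Gamma\to\ZZ/2\times A$, and this map has Zariski dense image. Denote
its second component by $\xi=(\xi_1,\xi_2):\Gamma\to\CC^2$. The forms
$\xi_1$ and $\xi_2$ are linearly independent over $\CC$. Fix
$g_0\in\Gamma$ such that $\rho(g_0)\notin G_f^\circ$.

The first lemma produces a candidate for evaluation at a zero of $F$,
which is shared by all the towers.

\begin{lemma}
\label{lemma:line}
For $k=1,2$, there is $\lambda_k\in E_k$ with the following property.
If $\rho_l$ belongs to one of the towers, and the image of $\rho_l(g)$
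in $B_k$ is a translation, then this translation lies in
$\CC\lambda_k$.
\end{lemma}

\begin{proof}
Let $\beta_l$ and $\beta$ be the homomorphisms to $B_k$ induced by
$\rho_l$ and $\rho$. Stokes vectors are nilpotent, so their images in
$\Lie B_k$ lie in $E_k$. Hence $\chi_k\circ\beta_l=\chi_k\circ\beta$.
If this character of $\Gamma$ is nontrivial, the commutative group
$\beta_l(\Gamma)$ contains a nontrivial homothety. It then contains no
nonzero translation, and we take $\lambda_k=0$.

Suppose now that all the $\beta_l$ take values in $E_k$, and consider
one tower. If $\chi_k$ is trivial on all its tori, these act trivially
on $E_k$. Then all its Stokes vectors map to zero, and $\beta_l=\beta$
for every $l$.

Otherwise, let $i$ be the largest index such that $\chi_k$ is
nontrivial on $T_i$. The image of $T_i$ in $B_k$ is the group of
homotheties with a certain center. No nonzero translation normalizes
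it, so $\beta_0=0$. Stokes vectors of level greater than $i$ map to
zero as before. Those of level less than $i$ map to zero because they
are fixed by $T_i$. Therefore $\beta_l=0$ for $l<i$ and $\beta_l=\beta$
for $l\geq i$, and $\beta$ vanishes on $\ker\mu_i$.

At least one tower is of the second kind, since the towers do not all
lie in $\ker\chi_k$. So $\beta(\Gamma)$ is a cyclic group, and we let
$\lambda_k$ be a generator.
\end{proof}

The second lemma produces one slope for each variable $t_j$. Its proof
explains why $G_f$ was taken to be disconnected.

\begin{lemma}
\label{lemma:slope}
For each $0\leq j\leq n$, there is a subgroup
$\Lambda_j\subset\Gamma$ of rank $r-1$ such that
\begin{equation}
\label{eqn:incidence}
b(\xi(g))\in\CC\,p_{j1}(\lambda_1)+\CC\,p_{j2}(\lambda_2)
\qquad\text{for all } g\in\Lambda_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $U'$ be the sum of the $U_l$ with $l\neq j$ and of the subspace
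$\CC^2\otimes(\CC u_1\oplus\CC u_2\oplus Z)$ of $U_j$. It is an
$H$-submodule, so $G_f$ acts transitively by affine maps on the plane
$U/U'\cong\CC^2\otimes v$. An element outside $G_f^\circ$ has a linear
part with eigenvalues $\pm\sqrt{-1}$, and hence exactly one fixed
point. The subgroup generated by each tower contains $\rho(g_0)$. If
each of these subgroups had a fixed point, they would all fix the same
point, and so would $G_f$. Thus one of the towers generates a subgroup
without a fixed point. We work with this tower.

Let $Q$ be the subgroup generated by its tori and by the semisimple
parts of the elements of $\rho_0(\Gamma)$. The identity component of
$Q$ is a torus. By the theorem of Mostow~\cite{Mos}, we may conjugate
the tower so that $Q\subseteq R$. This changes neither $\xi$ nor the
conclusion of Lemma~\ref{lemma:line}, because conjugation multiplies
translations by a scalar.

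The semisimple part $q_0$ of $\rho_0(g_0)$ lies in $R$ but not in
$R^\circ$, and it normalizes each $T_i$. In particular, the origin is
the only point of the plane fixed by $Q$. The unipotent parts of the
elements of $\rho_0(\Gamma)$ commute with $Q$, since a unipotent
element that normalizes a torus centralizes it. So they also fix the
origin. It follows that the origin is moved by the exponential of a
Stokes vector $\eta$, say of level $i$. In the decomposition
$\Lie G_f=U\oplus\Lie H$, the component $\eta_j\in U_j$ of $\eta$ then
has a nonzero projection to $\CC^2\otimes v$. As $T_i$ acts on $\eta$
by a nontrivial character, $\psi_j$ is nontrivial on $T_i$.

We claim that no weight in~\eqref{eqn:weights} is trivial on $T_i$.
Indeed, if one of $\psi_j\chi_k^{-1}$ and $\psi_j^{-1}\chi_k^{-1}$ were
trivial on $T_i$, conjugation by $q_0$ would show that both are. Then
$\psi_j^2$, and hence $\psi_j$, would be trivial on the torus $T_i$.

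Put $\Lambda_j=\ker\mu_i$, and let $g\in\Lambda_j$. Write
$\rho_{i-1}(g)=(u,h)$ with $u\in U$ and $h\in H$. This element
centralizes $T_i$. Hence $u$ is fixed by $T_i$, and by the claim its
component in $U_j$ is zero. Moreover $h\in H^\circ$, since the other
elements of $H$ invert $\psi_j$. Since $\rho_{i-1}(g)$ fixes $\eta$, we
conclude that $h$ fixes $\eta_j$.

One of the two coordinates of $\eta_j\in\CC^2\otimes W_j$ is a nonzero
multiple of a vector $v+c_1u_1+c_2u_2+z$, with $z\in Z$. The element
$h$ acts on this coordinate by the scalar $\psi_j(h)^{\pm1}$ times its
component in $B$. The coefficient of $v$ shows that the scalar is $1$.
Let $(\lambda'_k,h_k)$ be the component of $h$ in $B_k$.
By~\eqref{eqn:action},
\[
c_k(h_k^{-1}-1)=0,\qquad
b(\xi(g))=\sum_{k=1}^2c_kh_k^{-1}p_{jk}(\lambda'_k).
\]
If $c_k\neq0$, then $h_k=1$, and $\lambda_k'\in\CC\lambda_k$ by
Lemma~\ref{lemma:line}. This proves~\eqref{eqn:incidence}.
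\end{proof}

\begin{proposition}
\label{prop:necessary}
If $G_f$ is generated by a family of towers with a common monodromy,
then $f$ has a rational zero.
\end{proposition}

\begin{proof}
By~\eqref{eqn:incidence}, for each $j$ and each $g\in\Lambda_j$ there
are $c,c'\in\CC$ such that
\begin{equation}
\label{eqn:unwound}
\xi_1(g)=c\,\lambda_1(1),\qquad \xi_2(g)=c'\lambda_2(1),\qquad
c\,\lambda_1(t_jq)=c'\lambda_2(q)
\end{equation}
for all $q\in\CC[t]_{\leq\delta-1}$. As $\xi_1$ and $\xi_2$ are linearly
independent, each $\Lambda_j$ contains an element $g$ with
$\xi(g)\neq0$.

Take such an element for $j=0$. With $q=1$ we obtain
$\xi_1(g)=\xi_2(g)\neq0$. So $\lambda_1(1)$ and $\lambda_2(1)$ are
nonzero, and we rescale $\lambda_1$ and $\lambda_2$ to make both equal
to $1$. Then $c=c'\neq0$, and $\lambda_2$ is the restriction of
$\lambda_1$. For arbitrary $j$, the equations~\eqref{eqn:unwound} now
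read
\[
\xi_1(g)\,\lambda_1(t_jq)=\xi_2(g)\,\lambda_1(q),\qquad g\in\Lambda_j .
\]
Put $a_j=\lambda_1(t_j)$. The case $q=1$ shows that $\xi_2-a_j\xi_1$
vanishes on $\Lambda_j$. Hence $\xi_1$ does not vanish identically on
$\Lambda_j$, and $\lambda_1(t_jq)=a_j\lambda_1(q)$ for all $q$. Thus
$\lambda_1$ is evaluation at $a=(a_1,\dots,a_n)$. Since
$\lambda_1\in E_1$, the point $a$ is a zero of $F$. In particular
$(a_0,a_1,a_2)=(1,2,3)$.

It remains to see that $a$ is rational. The nonzero form
$\xi_2-a_j\xi_1$ vanishes on a subgroup of rank $r-1$, so it is a
multiple of some $\nu_j\in\Hom(\Gamma,\ZZ)$. The plane
$\CC\xi_1+\CC\xi_2$ is spanned by $\nu_0$ and $\nu_1$. It is therefore
defined over $\QQ$, and each $\nu_j$ gives a rational point of its
projective line. The projective isomorphism $t\mapsto[\xi_2-t\xi_1]$
sends $1$, $2$ and $3$ to rational points, so it is defined over $\QQ$.
It sends $a_j$ to $[\nu_j]$, and consequently $a_j\in\QQ$.
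\end{proof}

Together with the results of Section~\ref{sec:towers}, the last two
propositions determine when $G_f$ is a Galois group.

\begin{theorem}
\label{thm:diophantine}
Let $r\geq2$, let $w\in\RR^r$ be a weight vector, and let $f$ be a
polynomial with integer coefficients. The following are equivalent.
\begin{enumerate}[\quad 1.]
\item The polynomial $f$ has a rational zero.
\item The group $G_f$ is a differential Galois group over $K_w$.
\item The group $G_f$ is a local Galois group in $r$ variables.
\end{enumerate}
\end{theorem}

\begin{proof}
The first statement implies the second by
Proposition~\ref{prop:sufficient} and Theorem~\ref{thm:criterion}. The
second implies the third by Theorem~\ref{thm:criterion}. The third
implies the first by Theorem~\ref{thm:germs} and
Proposition~\ref{prop:necessary}.
\end{proof}

\begin{example}
\label{ex:square}
The group associated to $t^2-4$ is a local Galois group in two
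variables. The group associated to $t^2-2$ is not a local Galois group
in any number of variables, although it
satisfies~\eqref{eqn:supplement} for all $r\geq2$.
\end{example}

The main theorem of~\cite{OAI} states that no algorithm decides whether
a polynomial with integer coefficients has a rational zero, when the
number of variables is part of the input; see also~\cite{Sun}. It has
the following consequence.

\begin{corollary}
\label{coro:undecidable}
Fix $r\geq2$. There is no algorithm which, given polynomial equations
over $\QQ$ that define a solvable matrix group with two connected
components, decides whether this group is a local Galois group in $r$
variables. The same holds for differential Galois groups over $K_w$.
\end{corollary}

\begin{proof}
Definition~\ref{def:Gf} parametrizes $G_f$ by explicit matrices over
$\QQ$, so equations for $G_f$ can be computed from $f$ by elimination.
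By Theorem~\ref{thm:diophantine}, an algorithm as in the statement
would decide whether $f$ has a rational zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abh}
S.~S. Abhyankar, \emph{Local fundamental groups of algebraic
varieties}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1635--1641.

\bibitem{Boa}
P.~Boalch, \emph{Topology of the Stokes phenomenon}, arXiv:1903.12612.

\bibitem{HP}
D.~Harbater and M.~van der Put, \emph{Valued fields and covers in
characteristic $p$}, with an appendix by R.~Guralnick, Valuation theory
and its applications, Vol.~I, Fields Inst. Commun. 32, Amer. Math.
Soc., 2002.

\bibitem{Ked}
K.~S. Kedlaya, \emph{Good formal structures for flat meromorphic
connections, II: excellent schemes}, J. Amer. Math. Soc. \textbf{24}
(2011), 183--229.

\bibitem{Mal}
B.~Malgrange, \emph{La classification des connexions irr\'eguli\`eres
\`a une variable}, Math\'ematique et physique (Paris, 1979/1982),
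Progr. Math. 37, Birkh\"auser, 1983.

\bibitem{McD}
J.~McDonald, \emph{Fiber polytopes and fractional power series}, J.
Pure Appl. Algebra \textbf{104} (1995), 213--233.

\bibitem{MS}
C.~Mitschi and M.~F. Singer, \emph{On Ramis's solution of the local
inverse problem of differential Galois theory}, J. Pure Appl. Algebra
\textbf{110} (1996), 185--194.

\bibitem{Moc1}
T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor
$D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem{Moc2}
T.~Mochizuki, \emph{The Stokes structure of a good meromorphic flat
bundle}, J. Inst. Math. Jussieu \textbf{10} (2011), 675--712.

\bibitem{Mos}
G.~D. Mostow, \emph{Fully reducible subgroups of algebraic groups},
Amer. J. Math. \textbf{78} (1956), 200--221.

\bibitem{OAI}
OpenAI, \emph{Hilbert's tenth problem over the rational numbers},
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{vdPS}
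M.~van der Put and M.~F. Singer, \emph{Galois theory of linear
differential equations}, Grundlehren Math. Wiss. 328, Springer, 2003.

\bibitem{Ram}
J.-P. Ramis, \emph{About the solution of some inverse problems in
differential Galois theory by Hamburger equations}, Differential
equations, dynamical systems, and control science, Lecture Notes in
Pure and Appl. Math. 152, Dekker, 1994.

\bibitem{Sab1}
C.~Sabbah, \emph{Introduction to Stokes structures}, Lecture Notes in
Math. 2060, Springer, 2013.

\bibitem{Sab2}
C.~Sabbah, \emph{A remark on the irregularity complex},
arXiv:1609.01744.

\bibitem{SST}
M.~Saito, B.~Sturmfels and N.~Takayama, \emph{Gr\"obner deformations of
hypergeometric differential equations}, Springer, 2000.

\bibitem{Siu}
Y.-T. Siu, \emph{Techniques of extension of analytic objects}, Lecture
Notes in Pure and Appl. Math. 8, Dekker, 1974.

\bibitem{Stu}
B.~Sturmfels, \emph{On the decidability of Diophantine problems in
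combinatorial geometry}, Bull. Amer. Math. Soc. \textbf{17} (1987),
121--124.

\bibitem{Sun}
Z.-W. Sun, \emph{27 unknowns for Hilbert's tenth problem over the
rationals}, arXiv:2610.20691.

\bibitem{Tey}
J.-B. Teyssier, \emph{Skeletons and moduli of Stokes torsors},
arXiv:1609.01559.

\end{thebibliography}

\end{document}
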